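# The end point of the Fröhlich polaron spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** The energy–momentum relation of the three-dimensional Fröhlich polaron meets the continuum at a finite momentum $P_c$. We determine where and how this happens. At strong coupling, $P_c\sim\sqrt{2m_{\rm LP}}\,\alpha^2$, where $m_{\rm LP}$ is the Landau–Pekar mass. At every coupling, the gap closes quadratically at $P_c$ and the quasi-particle weight vanishes linearly, as Pitaevskii's threshold theory predicts. Both proofs use regeneration at the emptying times of an infinite-server queue.

## 1. Background and results

For $\alpha>0$ and $P\in\mathbb R^3$, consider the operator
$$H(P)=\tfrac12(P-P_f)^2+N+\frac{\sqrt\alpha}{\sqrt2\,\pi}\int\frac{a(k)+a^*(k)}{|k|}\,dk$$
on the bosonic Fock space over $L^2(\mathbb R^3)$, with vacuum $\Omega$. Put
$$E(P)=\inf\operatorname{spec}H(P),\quad E_0=E(0)\le0,\quad E_*=E_0+1,\quad \omega=E-E_0,$$
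$$P_c=\sup\{|P|:E(P)<E_*\},\qquad G(P,T)=\langle\Omega,e^{-TH(P)}\Omega\rangle .$$
We identify radial functions with functions of $|P|$. We use four known results.

**(K1)** The essential spectrum of $H(P)$ begins at $E_*$ [1, 2, 3]. A ground state, when it exists, is unique and is strictly positive in the representation of Section 2 [4]. So for $|P|<P_c$ there is a normalized ground state $\psi_P$, with quasi-particle weight $Z(P)=\langle\Omega,\psi_P\rangle^2>0$.

**(K2)** (Polzer [5].) The continuous function $E$ is nondecreasing in $|P|$ and concave in $|P|^2$. As $q\to0$, $\omega(q)\sim|q|^2/(2m_{\rm eff})$ with $1<m_{\rm eff}<\infty$. Hence $P_c\ge\sqrt{2m_{\rm eff}}$ and
$$\omega(q)\ge\omega(r)\min(1,|q|^2/r^2),\qquad r>0.\tag{1}$$

**(K3)** (Lieb, Lions [6].) On $\{\|\varphi\|_2=1\}$, the Pekar functional
$$\mathcal P(\varphi)=\tfrac12\|\nabla\varphi\|_2^2-\iint\frac{|\varphi(x)|^2|\varphi(y)|^2}{|x-y|}\,dx\,dy$$
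has a positive radial minimizer $\varphi_*$. Every minimizing sequence converges to it in $H^1$, up to translations and phases. Put $e_*=\mathcal P(\varphi_*)$ and $m_{\rm LP}=\frac{8\pi}3\int\varphi_*^4$. Pekar's trial state gives $E_0\le\alpha^2e_*$.

**(K4)** (Mitrouskas–Myśliwy–Seiringer [7], Brooks–Seiringer [8].) For fixed $p>0$,
$$\lim_{\alpha\to\infty}\omega(\alpha^2p)=\min\{p^2/(2m_{\rm LP}),\,1\}.$$

**Previous results on $P_c$.** In dimensions one and two the critical momentum is infinite [1]. In dimension three, Dahlbæk [9] proved $P_c<\infty$ for small $\alpha$, and Polzer gave criteria for finiteness [5, 10]. Finiteness for every $\alpha$ was proved in October 2026 [11]. There is no ground state for $|P|>P_c$ [5], nor, with an ultraviolet cutoff, at $P_c$ [2].

At strong coupling, (K4) gives $\liminf P_c/\alpha^2\ge\sqrt{2m_{\rm LP}}$. It gives no upper bound on $P_c$, because it does not distinguish a small gap from a zero gap. The shape of $E$ near $P_c$ is predicted by Pitaevskii's theory [12], and the end point was studied numerically in [13]. To my knowledge, neither the matching upper bound nor the predicted shape had been proved. We prove both.

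**Theorem 1 (location).** $\displaystyle\lim_{\alpha\to\infty}P_c/\alpha^2=\sqrt{2m_{\rm LP}}$.

**Theorem 2 (shape).** For every $\alpha>0$ there are $A_1,A_2\in(0,\infty)$ such that, as $P\uparrow P_c$,
$$E_*-E(P)\sim A_1(P_c-P)^2,\qquad E'(P)\sim2A_1(P_c-P),\qquad Z(P)\sim A_2(P_c-P).$$
Moreover, as $T\to\infty$,
$$e^{TE_*}G(P,T)\sim\begin{cases}\dfrac{A_2}{2\sqrt{\pi A_1}}\,T^{-1/2},&|P|=P_c,\\[2mm] A_3(P)\,T^{-3/2},&|P|>P_c,\end{cases}$$
with $0<A_3(P)<\infty$. In particular, $E$ is $C^1$ but not $C^2$ at $P_c$, and there is no ground state at $P_c$.

**Method.** Graham [14] found regeneration times for Hawkes processes with unbounded memory. He looks ahead at how long each Poisson cluster will last and waits until the resulting $M/G/\infty$ queue is empty. He then controls the Laplace transform of a cycle by Takács's formula and a domination argument.

For the polaron, the customers are phonons. The queue of all phonons was introduced by Mukherjee and Varadhan [15] and developed in [16, 5]. In Section 3 we apply the look-ahead and domination to the sub-queue of large-momentum phonons, whose cycles have operator-valued weights. This leads to Theorem 1 in Section 4. In Section 5 we analyse the busy period of the full queue at the abscissa of convergence of its Laplace transform, which gives Theorem 2.

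## 2. The phonon queue

Let $\nu(dk)=\alpha(2\pi^2|k|^2)^{-1}dk$. Equip the space $\Gamma$ of finite sets $\eta\subset\mathbb R^3$ with the measure $\mathfrak m=\sum_n\nu^{\otimes n}/n!$. Absorbing the form factors and a sign $(-1)^N$ into the wave functions identifies Fock space with $L^2(\mathfrak m)$. Then $\Omega=1_{\{\emptyset\}}$, $N(\eta)=|\eta|$, and $H(P)=D_P-J$, where
$$K(\eta)=\sum_{k\in\eta}k,\qquad D_P=\tfrac12|P-K|^2+N,$$
$$Jf(\eta)=\sum_{k\in\eta}f(\eta-k)+\int f(\eta+k)\,\nu(dk).$$
Here $\eta\pm k$ means adding or removing the point $k$. We repeatedly use Mecke's identity
$$\int\sum_{k\in\eta}F(k,\eta)\,\mathfrak m(d\eta)=\iint F(k,\eta+k)\,\nu(dk)\,\mathfrak m(d\eta)$$
and the inequality, valid for any weight $w>0$,
$$2|f(\eta)f(\eta+k)|\le w|f(\eta)|^2+w^{-1}|f(\eta+k)|^2.\tag{2}$$

By rearrangement, $\int(\frac12|y-k|^2+s)^{-1}\nu(dk)\le\alpha\sqrt{2/s}$ for all $y$. Taking $w=2(|\eta|+1)/(\frac12|P-K(\eta)-k|^2+32\alpha^2)$ in (2) gives a version of the Lieb–Yamazaki bound:
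$$\langle|f|,J|f|\rangle\le\tfrac12\langle f,(D_P+1+32\alpha^2)f\rangle.\tag{3}$$
Thus $H(P)$ is defined as a form on $\mathcal D=\operatorname{Dom}D_0^{1/2}$, and it depends analytically on $P$. Put
$$S_q=(H(q)-E_0+1)^{1/2}\ge1,\qquad V(k)=\sup_q\|S_q^{-1}S_{q-k}^{-1}\|=V(-k).$$
By (3), $D_q\le(2+32\alpha^2)S_q^2$. One of $|q-K|$ and $|q-k-K|$ exceeds $|k|/3$, so
$$V(k)\le2\sup_q\big\|1_{\{|q-K|>|k|/3\}}S_q^{-1}\big\|\le C_\alpha/|k|.\tag{4}$$

A *customer* is a triple $(s,t,k)$ consisting of an arrival time, a departure time and a momentum. On finite sets $\xi$ of customers define
$$\mathfrak M=\sum_n\frac1{n!}\Big(1_{\{0<s<t\}}e^{-(t-s)}\,ds\,dt\,\nu(dk)\Big)^{\otimes n}.$$
This is an unnormalized infinite-server queue. Let $\eta_t$ be the set of momenta present at time $t$.

For measurable $A\subset\Gamma$, let $H_A(q)$ be the restriction of the form $H(q)$ to functions supported in $A$. Divide $[0,T]$ into consecutive intervals $I_j$, and let $q(t)=q_j$ on $I_j$. Then
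$$\Big\langle\Omega,\prod_j1_{A_j}e^{-|I_j|H_{A_j}(q_j)}1_{A_j}\,\Omega\Big\rangle=\int e^{-\frac12\int_0^T|q(t)-K(\eta_t)|^2dt}\,\mathfrak M(d\xi),\tag{5}$$
where the integral is over those $\xi$ in which everyone leaves before $T$ and $\eta_t\in A_j$ for $t\in I_j$.

With an ultraviolet cutoff in $J$, (5) is the Dyson expansion, each annihilation being paired with the creation of the same phonon. The cutoff is removed by monotone convergence. The resolvents converge strongly because, by (3), their Neumann series converge and have nonnegative kernels.

## 3. Regeneration of the hard phonons

Fix $\Lambda>0$ and call a customer *hard* if $|k|>\Lambda$. Let $\Pi$ be the indicator of configurations with no hard customer. Let $H_\Lambda(P)$ be the corresponding restriction of $H(P)$, and let $E_\Lambda(P)\ge E_0$ be the bottom of its spectrum.

**Proposition 3.** Suppose that $\delta:=E_\Lambda(P)-E_*>0$ and
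$$\theta:=\int_{|k|>\Lambda}\frac{2V(k)^2}{\omega(P-k)}\,\nu(dk)<\frac1{2+2/\delta}.$$
Then $|P|\ge P_c$.

*Proof.* We show that $\int_0^\infty e^{TE_*}G(P,T)\,dT<\infty$. This suffices, since $G(P,T)\ge Z(P)e^{-TE(P)}$ when $|P|<P_c$.

The service intervals of the hard customers merge into disjoint busy periods. In each period, select the customer who opens it. Whenever the last selected customer leaves, look ahead and select the hard customer present who will leave last. Stop when none is present. (This is also the lace construction of Brydges and Spencer [17].)

Customer $i+1$ arrives after customer $i-1$ has left, since otherwise he would have been preferred to customer $i$. So the selected times satisfy
$$s_1<s_2<t_1<s_3<t_2<\dots<s_n<t_{n-1}<t_n.$$
At most two selected customers are present at once, and each is the only selected customer present during exactly one interval. Call any union of such chains, with disjoint time spans, a *skeleton*.

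In the expression (5) for $G(P,T)$, sum over the possible skeletons $\zeta\subset\xi$. Keep only one constraint on $\xi\setminus\zeta$: it has no hard customer present at times not covered by $\zeta$. This gives an upper bound. By the multivariate Mecke identity, $\zeta$ and $\xi\setminus\zeta$ are then integrated against $\mathfrak M\otimes\mathfrak M$.

Integrate out $\xi\setminus\zeta$ by (5), with $q(t)$ equal to $P$ minus the skeleton momentum present at $t$. Then multiply by $e^{TE_*}$ and integrate over the lengths of the intervals into which the skeleton divides $[0,T]$. An interval with zero, one or two skeleton customers contributes, respectively,
$$\Pi(H_\Lambda(P)-E_*)^{-1}\Pi,\qquad(H(P-k)-E_0)^{-1},\qquad(H(P-k-k')-E_0+1)^{-1}.$$
Each has the form $S_q^{-1}RS_q^{-1}$ for the relevant $q$. The norm of $R$ is at most $1+2/\delta$, $2/\omega(P-k)$ and $1$, respectively.

At the arrival and at the departure of a skeleton customer $k$, the two adjacent factors $S^{-1}$ combine to an operator of norm at most $V(k)$. After integration over $k$, each skeleton customer therefore contributes at most $\theta$. Each busy period contributes at most $\theta/(1-\theta)$. Hence
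$$\int_0^\infty e^{TE_*}G(P,T)\,dT\le\sum_{j\ge0}(1+2/\delta)^{j+1}\Big(\frac\theta{1-\theta}\Big)^j<\infty.\qquad\square$$

This recovers the finiteness of $P_c$ from [11], which we need in Section 5. For fixed $\alpha$ and $\Lambda\ge1$, (1) and (4) give $\theta\le C_\alpha/\Lambda$ uniformly in $P$. Fix $\Lambda$ with $\theta<1/4$. Without hard customers $|K|\le\Lambda N$, so (3) gives $E_\Lambda(P)\to\infty$ as $|P|\to\infty$.

## 4. Proof of Theorem 1

In this section $\alpha$ is large, constants do not depend on $\alpha$, and
$$L=\alpha^{1/11},\qquad\Lambda=\alpha L.$$
The next two lemmas verify the two hypotheses of Proposition 3.

**Lemma 4.** $V(k)\le C/|k|$ for $|k|>\Lambda$.

*Proof.* Fix $q$ and $f\in\mathcal D$ with $\|S_qf\|\le1$. Replacing $f$ by $|f|$ does not increase the energy, so assume $f\ge0$. Write $y=q-K(\eta)$ and $y'=y-k$. Let $N_r$ count the points of modulus greater than $r$, and set
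$$X(r)=\langle f,1_{\{|y|>r\}}D_qf\rangle,\qquad Y(r)=\langle f,N_rf\rangle,\qquad F=X+Y.$$
By (3), $F(r)\le C\alpha^2$ for all $r$. For $r\ge\alpha$, put $\epsilon=(\alpha/r)^{1/2}$ and
$$I=2\iint_{\max(|y|,|y'|)>2r}f(\eta)f(\eta+k)\,\nu(dk)\,\mathfrak m(d\eta).$$
We bound $I$ by (2) on three regions, using $\nu(|k|\le R)\le\alpha R$ and $\int_{|k|>r}|k|^{-2}\nu(dk)\le\alpha/r$.

- If $|k|\le r$, then both $|y|$ and $|y'|$ exceed $r$. The weight $w=1/\epsilon$ gives at most $3\epsilon X(r)$.
- If $|k|>r$ and $|y'|\le|y|$, then $|y|>2r$ and $|k|\le2|y|$. The weight $w=1/\epsilon$ gives at most $2\epsilon X(r)+\epsilon Y(r)$.
- If $|k|>r$ and $|y'|>|y|$, then $|y'|>2r$ and $|k|\le2|y'|$. The weight $w=(N_r(\eta)+1)/(\epsilon|y'|^2)$ gives at most $4\epsilon(Y(r)+1)+2\epsilon X(r)$.

Thus $I\le7\epsilon(F(r)+1)$.

Let $f_1=1_{\{|y|\le2r\}}f$. Then
$$\langle f,H(q)f\rangle=\langle f_1,H(q)f_1\rangle+X(2r)-I.$$
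We have $f_1(\eta)f_1(\eta+k)=0$ for $|k|>4r$. So we may freeze the points of modulus greater than $4r$ and apply $H(\cdot)\ge E_0$ to the remaining ones. Since $E_0\le0$, this gives
$$\langle f_1,H(q)f_1\rangle\ge E_0\|f\|^2+\langle f_1,N_{4r}f_1\rangle.$$
Hence $X(2r)+\langle f_1,N_{4r}f_1\rangle\le1+I$, and
$$F(4r)\le2X(2r)+\langle f_1,N_{4r}f_1\rangle\le16+14\epsilon F(r).$$

For $R\ge\Lambda/3$, apply this with $r=4^{-j}R$, $j=1,\dots,44$. Each time $\epsilon\le C\alpha^{-1/22}$, so the a priori bound $F\le C\alpha^2$ improves to $F(R)\le C$. Therefore $\|1_{\{|y|>R\}}S_q^{-1}\|\le C/R$. The first inequality in (4) finishes the proof. $\square$

**Lemma 5.** For fixed $p>0$,
$$\liminf_{\alpha\to\infty}\big(E_\Lambda(\alpha^2p)-E_0\big)\ge\frac{p^2}{2m_{\rm LP}}.$$

Unlike (K4), this bound is not truncated at $1$.

*Proof.* Let $W$ be a three-dimensional Brownian motion. For $\lambda\ge0$ put
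$$Q_k=\frac12\int_0^T\!\!\int_0^Te^{-|t-s|}e^{ik\cdot(W_t-W_s)}\,ds\,dt\ge0,\qquad\mu_\lambda=\Big(1+\frac{\lambda k_1^2}{\alpha^2}\Big)1_{\{|k|\le\Lambda\}}\,\nu,$$
$$\Phi(\lambda)=\limsup_{T\to\infty}\frac1T\log\mathbb E\exp\int Q_k\,\mu_\lambda(dk).$$
By Hölder's inequality, $\Phi$ is convex.

*Step 1: tilting the service rates.* Let $G_\Lambda(P,T)=\langle\Omega,e^{-TH_\Lambda(P)}\Omega\rangle$. Then
$$E_\Lambda(P)=-\lim_{T\to\infty}T^{-1}\log G_\Lambda(P,T).$$
Indeed, the semigroup preserves positivity and $e^{-H_\Lambda(P)}\Omega$ is strictly positive, so the functions dominated by its multiples are dense.

Take $P=\alpha^2p\,e_1$ and $v=\alpha^{-2}(p/m_{\rm LP})e_1$. In (5), insert
$$\tfrac12|P-K|^2=\tfrac12|P-v-K|^2+v\cdot(P-K)-\tfrac12|v|^2,$$
and use $e^{-\frac12\int|h|^2}=\mathbb E\,e^{-i\int h\cdot dW}$. Summing over the customers gives
$$G_\Lambda(P,T)=e^{-T(v\cdot P-|v|^2/2)}\,\mathbb E\Big[e^{-i(P-v)\cdot W_T}\exp\int\mu_0(dk)\iint_{0<s<t<T}e^{-(t-s)(1-v\cdot k)}e^{ik\cdot(W_t-W_s)}\,ds\,dt\Big].\tag{6}$$
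The same identity with $P=v=0$ shows that $\Phi(0)=-E_\Lambda(0)\le-E_0$.

Take the modulus inside the expectation in (6) and symmetrize in $k$. The time kernel becomes $e^{-|t|}\cosh(xt)$, where $x=v\cdot k$ and $|x|\le|v|\Lambda\to0$. Its Fourier transform at frequency $y$ is
$$\frac{2(1-x^2+y^2)}{(1-x^2+y^2)^2+4x^2y^2}\le\frac1{1-x^2}\cdot\frac2{1+y^2}.$$
By Plancherel's theorem, the real part of the exponent is at most $\int Q_k(1-(v\cdot k)^2)^{-1}\mu_0(dk)$. Consequently
$$E_\Lambda(P)\ge\frac{p^2}{m_{\rm LP}}-\frac{|v|^2}2-\Phi(\lambda_0),\qquad\lambda_0=\frac{\alpha^2|v|^2}{1-|v|^2\Lambda^2}\sim\frac{p^2}{m_{\rm LP}^2\alpha^2}.\tag{7}$$

*Step 2: a leading-order bound at a much larger parameter.* Let $\lambda_1=L^{-3}$ and $\mu=\mu_{\lambda_1}$. The total mass of $\mu$ is at most $2\alpha^2L$. On $L^2(\mathbb R^3)$ tensored with the Fock space over $L^2(\mu)$, consider
$$\mathbb H=-\tfrac12\nabla_x^2+N-a(g_x)-a^*(g_x),\qquad g_x(k)=e^{-ik\cdot x}.$$
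Formula (6) for its zero-momentum fibre gives $-\Phi(\lambda_1)\ge\inf\operatorname{spec}\mathbb H$. We bound this by the method of Lieb and Thomas [18].

By IMS localization and translation invariance, we may restrict to $|x|\le\ell$ at a cost $C\ell^{-2}$. Cover $\{|k|\le\Lambda\}$ by $M\le C(\Lambda/d)^3$ disjoint cubes of side $d$. Split $L^2(\mu)$ into the functions constant on each cube and their orthogonal complement.

Completing the square, the modes in the complement contribute at least $-\|g_x^\perp\|^2\ge-3d^2\ell^2\mu(\mathbb R^3)$. On the remaining modes, anti-normal ordering costs at most $M$, and coherent states replace the field by a classical one. Minimizing over that field, and writing $\hat\rho(k)=\int e^{-ik\cdot x}|\varphi(x)|^2dx$, we get
$$-\Phi(\lambda_1)\ge\inf_{\|\varphi\|_2=1}\Big[\tfrac12\|\nabla\varphi\|_2^2-\int|\hat\rho|^2d\mu\Big]-C\big(\ell^{-2}+d^2\ell^2\alpha^2L+(\Lambda/d)^3\big).$$
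Choose $\ell=L^2/\alpha$ and $d=\alpha L^{-5}$. Since $\alpha^2=L^{22}$, the error is $O(\alpha^2L^{-4})=o(\alpha^2\lambda_1)$. After rescaling lengths by $\alpha$, the infimum is at least
$$\alpha^2\inf_\varphi\big[\mathcal P(\varphi)-\lambda_1\mathcal R_L(\varphi)\big],\qquad\mathcal R_L(\varphi)=\int_{|k|\le L}\frac{k_1^2|\hat\rho(k)|^2}{2\pi^2|k|^2}\,dk.$$

The term $\lambda_1\mathcal R_L(\varphi)$ is at most $L^{-1}$ times the Coulomb term in $\mathcal P$, hence at most $CL^{-1}\|\nabla\varphi\|_2$. So functions $\varphi_L$ that attain the infimum to within $\lambda_1^2$ are bounded in $H^1$ and form a minimizing sequence for $\mathcal P$. By (K3), their densities converge in $L^2$ to $\varphi_*^2$, up to translations. Thus $\limsup\mathcal R_L(\varphi_L)\le\mathcal R_\infty(\varphi_*)=m_{\rm LP}/2$. Using $\mathcal P\ge e_*$ and $E_0\le\alpha^2e_*$, we conclude that
$$\Phi(\lambda_1)+E_0\le\alpha^2\lambda_1\big(m_{\rm LP}/2+o(1)\big).$$

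*Step 3: convexity.* Since $0<\lambda_0<\lambda_1$ and $\Phi(0)+E_0\le0$,
$$\Phi(\lambda_0)+E_0\le\frac{\lambda_0}{\lambda_1}\big(\Phi(\lambda_1)+E_0\big)\le\frac{p^2}{2m_{\rm LP}}+o(1).$$
Inserting this in (7) proves the lemma. $\square$

*Proof of Theorem 1.* The lower bound follows from (K4). For the upper bound, fix $p>\sqrt{2m_{\rm LP}}$ and let $|P|=\alpha^2p$. By Lemma 5, $\delta=E_\Lambda(P)-E_*$ is bounded below by a positive constant.

By (K4) and (1) with $r=\alpha^2$, we have $1/\omega(q)\le C(1+\alpha^4/|q|^2)$. Apply Lemma 4 and split the integral at $|P-k|=|P|/2$:
$$\theta\le C\alpha\int_{|k|>\Lambda}\frac1{|k|^4}\Big(1+\frac{\alpha^4}{|P-k|^2}\Big)dk\le C_p\Big(\frac\alpha\Lambda+\frac1\alpha\Big)\longrightarrow0.$$
Proposition 3 gives $P_c\le\alpha^2p$ for large $\alpha$. $\square$

## 5. Proof of Theorem 2

Now fix $\alpha$ and an arbitrary $P_2>P_c$. All estimates are uniform in $P_c/2\le|P|\le P_2$. We write $z=E_*-\Delta$ with $0<\Delta\le1$.

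### 5.1 The busy period

Let $H^\circ(P)$ be the restriction of $H(P)$ to $\{N\ge1\}$, and let $E^\circ(P)\ge E(P)$ be the bottom of its spectrum. By (3), $j=1_{\{N=1\}}$ defines a bounded functional on $\mathcal D$. For $z<E^\circ(P)$ define
$$u_{P,z}=\Omega+(H^\circ(P)-z)^{-1}j\ge0,\qquad\Sigma(P,z)=\langle j,(H^\circ(P)-z)^{-1}j\rangle,$$
$$b(P,z)=\tfrac12|P|^2-z-\Sigma(P,z).$$
Then
$$(H(P)-z)u_{P,z}=b(P,z)\,\Omega,\qquad\partial_zb=-\|u_{P,z}\|^2.\tag{8}$$
For $z<E(P)$ this yields the analogue of Takács's formula:
$$\int_0^\infty e^{zT}G(P,T)\,dT=\frac1{b(P,z)}.\tag{9}$$
In particular, $b(P,z)>0$ for $z<E(P)$.

The Dyson expansion expresses $\Sigma$ as the integral of $\exp(z\tau-\frac12\int_0^\tau|P-K(\eta_t)|^2dt)$ over busy periods $[0,\tau]$. As in [15, 5], this is a Gaussian mixture. To see it, write $|k|^{-2}=\int_0^\infty e^{-w|k|^2}dw$ for each customer. For fixed times and $w$'s, the Gaussian integral over the momenta is a positive constant times $e^{-\chi|P|^2}$, with $\chi\ge0$. So there is a positive measure $\varrho$, independent of $P$ and $z$, such that
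$$\Sigma(P,z)=\int e^{-\chi|P|^2+z\tau}\,\varrho(d\chi,d\tau).\tag{10}$$

We also have
$$E^\circ(P)<E_*\quad\Longrightarrow\quad\Sigma(P,z)\to\infty\ \text{ as }z\uparrow E^\circ(P).\tag{11}$$
Indeed, by (K1) and the min–max principle, $H^\circ(P)$ then has a ground state $\phi\ge0$. If $\phi$ vanishes on $\{N=n\}$ for some $n\ge1$, its equation forces it to vanish on $\{N=n+1\}$. Hence $\langle j,\phi\rangle>0$, which proves (11).

For $|P|<P_c$, (9) and (11) show that $E(P)<E^\circ(P)$. Thus $\psi_P/\psi_P(\emptyset)=u_{P,E(P)}$, and
$$b(P,E(P))=0,\qquad Z(P)=\|u_{P,E(P)}\|^{-2}.\tag{12}$$

### 5.2 Positive solutions near the threshold

Write $a_\eta f(\eta')=f(\eta\cup\eta')$ and $a_k=a_{\{k\}}$. If $N_B$ counts the points in a set $B$, then $\langle f,N_Bf\rangle=\int_B\|a_kf\|^2\nu(dk)$.

We need the standard pull-through formula. If $u,g\in\mathcal D$ and $(H(P)-z)u=g$, for any $P$ and real $z$, then for almost every $k$
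$$a_ku\in\mathcal D,\qquad(H(P-k)+1-z)\,a_ku=u+a_kg.\tag{13}$$
To check the domain statement, test the equation with $w^2u$, where $w=(1+N\wedge n)^{1/2}$. We have $w(\eta)^2+w(\eta+k)^2\le3w(\eta)w(\eta+k)$, so (3) bounds $\langle wu,D_Pwu\rangle$ uniformly in $n$. Thus $\langle u,ND_Pu\rangle<\infty$ and $a_ku\in\mathcal D$. The identity follows by evaluating the equation, which holds almost everywhere, at $\eta+k$.

For the ground state at rest, (13) gives $a_k\psi_0=S_{-k}^{-2}\psi_0$. This is smooth in $k$ and has norm at most $V(k)$. Iterating (13) gives
$$\|a_\eta\psi_0\|\le\frac1{|\eta|}\sum_{k\in\eta}\|a_{\eta-k}\psi_0\|\le1.$$

**Lemma 6.** Suppose that $0\le u\in\mathcal D$ and $(H(P)-z)u=b\,\Omega+c\,\psi_0$, with $b\in\mathbb R$ and $c\ge0$. Put
$$\sigma=u(\emptyset)+|b|+c,\qquad h=\langle\psi_0,u+c\,a_P\psi_0\rangle\ge0,\qquad\kappa(P)=\frac{\sqrt2\,\alpha\,m_{\rm eff}^{3/2}}{|P|^2}.$$

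**(a)** For every $\epsilon>0$ there are $C_\epsilon,\Delta_\epsilon>0$ such that, for $\Delta\le\Delta_\epsilon$,
$$\Big|\,\|u\|-\kappa(P)^{1/2}h\,\Delta^{-1/4}\Big|\le\epsilon\|u\|+C_\epsilon\sigma.$$

**(b)** There are $C,\Delta_0>0$ such that $\|u\|\le C\sigma\Delta^{-3/8}$ for $\Delta\le\Delta_0$.

*Proof.* Put $U=\|u\|+\sigma$. Testing the equation with $u$ gives $\|S_Pu\|\le CU$, and so $\langle u,Nu\rangle\le CU^2$. By (13) and its iterates,
$$a_ku=(H(P-k)-E_0+\Delta)^{-1}(u+c\,a_k\psi_0),\tag{14}$$
$$\|a_\eta u\|\le c+\sum_{k\in\eta}\|a_{\eta-k}u\|\qquad(|\eta|\ge2).\tag{15}$$
Let $B=\{k:|k-P|\le\delta\}$ with $0<\delta\le\delta_0$. Here $\delta_0<P_c/4$ is a small constant. In particular, for $|q|\le\delta_0$ the ground state $\psi_q$ is smooth in $q$ and has a uniform spectral gap.

*Step 1: configurations with no point in $B$.* The part of $\|u\|^2$ carried by $\{N>n\}$ is at most $CU^2/n$. For large $|k|$, (14) and (4) give $\|a_ku\|\le CU/|k|$. So for large $M$, configurations with a point of modulus greater than $M$ carry at most $CU^2/M$.

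Let $\mathcal K$ be the set of the remaining configurations. Since $u\ge0$ and $c\psi_0\ge0$, the equation implies
$$\int u(\eta+k)\,\nu(dk)\le(D_P(\eta)-z)\,u(\eta)+|b|\,1_{\{\eta=\emptyset\}}.\tag{16}$$
The function $D_P$ is bounded on $\mathcal K$. Integrating (16) over successive particle numbers therefore gives $\int_{\mathcal K}u\,d\mathfrak m\le C_{n,M}\sigma$.

On $\mathcal K\cap\{N_B=0\}$, (1), (14) and (15) give $u(\eta)\le\|a_\eta u\|\le C_{n,\delta}U$. This set thus carries at most $C_{n,M,\delta}\,\sigma U$. Choosing $n$ and $M$ in terms of $\delta$, we obtain
$$\|1_{\{N_B=0\}}u\|^2\le\delta U^2+C_\delta\sigma^2.$$

*Step 2: configurations with two points in $B$.* By (15) and $\nu(B)\le C\delta^3$,
$$\langle u,N_B(N_B-1)u\rangle\le C\delta^3\big(\langle u,N_Bu\rangle+c^2\big).$$
Since $1-1_{\{N_B=0\}}\le N_B\le1+N_B(N_B-1)$ and $\delta_0$ is small, the two steps give
$$\Big|\,\|u\|-\|N_B^{1/2}u\|\,\Big|\le C\sqrt\delta\,U+C_\delta\sigma.\tag{17}$$

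*Step 3: proof of (a).* For $k=P-q\in B$, separate the ground state in (14):
$$a_ku=\frac{h(q)}{\omega(q)+\Delta}\,\psi_q+O(U),\qquad h(q)=\langle\psi_q,u+c\,a_{P-q}\psi_0\rangle.\tag{18}$$
Here $h(0)=h$, and $h(\cdot)$ has $C^2$ norm at most $CU$. By (1), replacing $h(q)$ by $h$ causes an error $O(U/|q|)$. Its norm in $L^2(B,\nu)$ is $O(\sqrt\delta\,U)$. Hence
$$\|N_B^{1/2}u\|=h\sqrt I+O(\sqrt\delta\,U),\qquad I=\int_B\frac{\nu(dk)}{(\omega(P-k)+\Delta)^2}.$$
Substitute $q=\sqrt\Delta\,x$. For fixed $\delta$, dominated convergence gives
$$\sqrt\Delta\,I\longrightarrow\frac\alpha{2\pi^2|P|^2}\int\frac{dx}{(1+|x|^2/(2m_{\rm eff}))^2}=\kappa(P).$$
Together with (17), this proves (a) on choosing first $\delta$ and then $\Delta$ small.

*Step 4: proof of (b).* By (16) at $\eta=\emptyset$, we have $\int u(\{k\})\,\nu(dk)\le C\sigma$. The integrand is nonnegative, so we may restrict to $|k-P|\le r$, where $\sqrt\Delta\le r\le\delta_0$. The vacuum component of (18) then gives
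$$\int_{|q|\le r}\frac{F(q)}{\omega(q)+\Delta}\,dq\le C\sigma+CUr^3,\qquad F(q)=\frac{h(q)\,\psi_q(\emptyset)}{|P-q|^2}.$$
We have $F(0)\ge h/C$ and $\|F\|_{C^2}\le CU$. The linear Taylor term of $F$ integrates to zero because $\omega$ is even. So the left side is at least $hr/C-CUr^3$, and
$$h\le C\sigma/r+CUr^2.$$
By (a), $U\le C(h\Delta^{-1/4}+\sigma)$. Take $r$ to be a sufficiently small constant times $\Delta^{1/8}$, and absorb the term containing $h$ on the right. This gives $h\le C\sigma\Delta^{-1/8}$, and (b) follows. $\square$

### 5.3 The transform at the threshold

The exponent in (b) is not sharp, but its square is integrable in $\Delta$. That is enough to obtain the exact asymptotics.

**Proposition 7.** There is $P_1<P_c$ such that $E^\circ(P)\ge E_*$ and $\sup_{z<E_*}\Sigma(P,z)\le C$ for $P_1\le|P|\le P_2$. Uniformly on this range,
$$\|u_{P,E_*-\Delta}\|^2=(\gamma(P)+o(1))\,\Delta^{-1/2}\qquad(\Delta\downarrow0),\tag{19}$$
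where $\gamma$ is continuous and strictly positive.

*Proof.* Apply Lemma 6(b) to $u=u_{P,z}$, for which $c=0$ and $\sigma\le C(1+\Sigma)$. By (8),
$$0\le\partial_z\Sigma\le C_1(1+\Sigma)^2\Delta^{-3/4}\qquad(\Delta\le\Delta_0,\ z<E^\circ(P)).\tag{20}$$
Put $C_0=1+P_2^2/2-E_0$. Choose $0<\Delta_1\le\Delta_0$ with $4C_1\Delta_1^{1/4}\le1/(2C_0)$, and put $z_1=E_*-\Delta_1$. Choose $P_1\in(P_c/2,P_c)$ with $E(P_1)>z_1$.

For $P_1\le|P|\le P_2$, (9) gives $1+\Sigma(P,z_1)\le C_0$. Integrating (20),
$$\frac1{1+\Sigma(P,z)}\ge\frac1{C_0}-4C_1\Delta_1^{1/4}\ge\frac1{2C_0}\qquad\text{for }z_1\le z<\min(E^\circ(P),E_*).$$
By (11), $E^\circ(P)\ge E_*$. This proves the first assertion. It also shows that $\sigma\le C$ and $\|u\|\le C\Delta^{-3/8}$.

Next let $h(P,z)=\langle\psi_0,u_{P,z}\rangle$ and
$$\tilde u=(H^\circ(P)-z)^{-1}\big(\psi_0-\psi_0(\emptyset)\Omega\big)\ge0.$$
Then $\tilde u(\emptyset)=0$ and $\langle j,\tilde u\rangle=h(P,z)-\psi_0(\emptyset)$. Consequently
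$$(H(P)-z)\tilde u=\psi_0-h(P,z)\,\Omega.$$
Lemma 6(b), applied to $\tilde u$, gives $\|\tilde u\|\le C(1+h(P,z))\Delta^{-3/8}$. Therefore
$$0\le\partial_zh(P,z)=\langle\tilde u,u\rangle\le C(1+h(P,z))\,\Delta^{-3/4}.$$
By Gronwall's inequality, $h(P,z)$ is bounded and converges uniformly in $P$ as $z\uparrow E_*$. It is continuous in $P$ for each $z<E_*$, so the limit $h_*(P)$ is continuous. Also $h_*\ge\psi_0(\emptyset)>0$. Lemma 6(a) now gives (19) with $\gamma=\kappa h_*^2$. $\square$

*Proof of Theorem 2.* By Proposition 7 and monotone convergence, the integral (10) is finite at $(P_1,E_*)$. By dominated convergence, $b$ and $\partial_Pb$ extend continuously to $P>P_1$, $z\le E_*$, and $\partial_Pb\ge P$ there. Because $P_1<P_c$, it follows that
$$\beta:=\partial_Pb(P_c,E_*)\in(0,\infty).$$
Letting $P\uparrow P_c$ in (12) gives $b(P_c,E_*)=0$. Hence $b(P,E_*)>0$ for $P>P_c$. Integrating (8) and (19),
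$$b(P,E_*-\Delta)=b(P,E_*)+(2\gamma(P)+o(1))\sqrt\Delta,\tag{21}$$
uniformly for $P$ near $P_c$.

Put $\gamma_c=\gamma(P_c)$. Take $P<P_c$ and $\Delta=E_*-E(P)$, so that the left side of (21) vanishes. As $P\uparrow P_c$,
$$\sqrt{E_*-E(P)}\sim\frac\beta{2\gamma_c}\,(P_c-P).$$
By (12) and (19), $Z(P)\sim\sqrt\Delta/\gamma_c$. Differentiating $b(P,E(P))=0$ gives $E'(P)=Z(P)\,\partial_Pb(P,E(P))\sim\beta Z(P)$. These are the first three assertions, with
$$A_1=\frac{\beta^2}{4\gamma_c^2},\qquad A_2=\frac\beta{2\gamma_c^2}.$$

For $|P|\ge P_c$, the function $g(T)=e^{TE_*}G(P,T)$ is nonincreasing. At $P_c$, (9) and (21) give
$$\int_0^\infty e^{-\Delta T}g(T)\,dT\sim\frac1{2\gamma_c\sqrt\Delta}.$$
Karamata's Tauberian theorem and the monotone density theorem give $g(T)\sim(2\gamma_c\sqrt{\pi T})^{-1}$, which is the stated formula. Since $g(T)\to0$, (K1) excludes a ground state at $P_c$.

For $P_c<|P|\le P_2$, differentiating (9) gives
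$$\int_0^\infty e^{-\Delta T}\,Tg(T)\,dT=\frac{\|u_{P,z}\|^2}{b(P,z)^2}\sim\frac{\gamma(P)}{b(P,E_*)^2}\,\Delta^{-1/2}.$$
Apply Karamata's theorem, and then the monotone density theorem in the variable $T^2$. This gives $g(T)\sim A_3(P)T^{-3/2}$ with $A_3(P)=\gamma(P)/(\sqrt\pi\,b(P,E_*)^2)$. Since $P_2$ was arbitrary, the proof is complete. $\square$
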